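# Global stability of rarefaction waves of arbitrary strength for a viscous heat-conducting gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the outflow and impermeable wall problems for a viscous heat-conducting ideal gas, we prove that a rarefaction wave of any strength attracts every solution with $H^1$ data and positive density and temperature, for every $\gamma>1$. Nothing is assumed to be small. The result extends to superpositions with a weak boundary layer, which may be degenerate, and to the Cauchy problem. The main tool is an estimate for the entropy flux through cold regions that needs no pointwise bound on the solution.

## 1. Results

On $x>0$ consider
$$
\rho_t+(\rho u)_x=0,\qquad \rho(u_t+uu_x)+p_x=\mu u_{xx},\qquad c_v\rho(\theta_t+u\theta_x)+pu_x=\kappa\theta_{xx}+\mu u_x^2, \tag{1.1}
$$
with $(u,\theta)(t,0)=(u_-,\theta_-)$. Here $p=R\rho\theta$, $c_v=R/(\gamma-1)$, and the constants $R,\mu,\kappa>0$, $\gamma>1$ are arbitrary. Write $v=1/\rho$ and $U=(v,u,\theta)$.

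Fix a left state $U_m$ and a right state $U_+\ne U_m$, with positive volumes and temperatures, joined by a centered 3-rarefaction wave $U^R(t,x)$ of the Euler equations. Assume, as in [1], that
$$
-\sqrt{R\gamma\theta_m}\le u_m\le0. \tag{1.2}
$$
A *layer of size $\delta$* is a stationary solution $\tilde U(x)$ of (1.1) with the given boundary values such that
$$
(1+x)^{3/4}|\tilde U-U_m|+(1+x)^{7/4}|\tilde U'|+(1+x)^2\big(|\tilde U''|+\max\{-\tilde u',0\}\big)\le\delta. \tag{1.3}
$$
If $u_m=0$, we allow only $\tilde U\equiv U_m$.

Let $\tilde\delta=|(u_--u_m,\theta_--\theta_m)|$. The exponentially decaying layers used in [1] satisfy (1.3) with $\delta=C\tilde\delta$. For the degenerate sonic layers, [3, Proposition 1.1 and §2.2] gives, with $\varpi=\tilde\delta/(1+\tilde\delta x)$,
$$
|\partial_x^k(\tilde U-U_m)|\le C\varpi^{k+1}+C\tilde\delta e^{-cx},\qquad \tilde u'\ge-C\varpi^3-C\tilde\delta e^{-cx}.
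$$
These layers therefore satisfy (1.3) with $\delta=C\tilde\delta^{1/4}$.

Initial data have *size $K$* if they satisfy the boundary condition, $\|U_0-U_+\|_{H^1}\le K$, and $v_0,\theta_0\ge1/K$.

**Theorem 1.** *Assume (1.2), and let $K$ be arbitrary.*

*(a) If $(u_-,\theta_-)=(u_m,\theta_m)$, then all data of size $K$ generate a unique global strong solution. Its density and temperature have positive upper and lower bounds independent of time, and*
$$
\sup_{t\ge1}\|(U-U^R)(t)\|_{H^1}<\infty,\qquad \lim_{t\to\infty}\|(U-U^R)(t)\|_{L^\infty}=0 .
$$
*(b) There is $\delta_0>0$, depending only on $K,U_m,U_+$ and the gas constants, such that if the boundary data admit a layer of size $\delta\le\delta_0$, the same conclusions hold with $U^R$ replaced by $U^R+\tilde U-U_m$.*

**Theorem 2.** *Consider the same gas on the whole line, in the Lagrangian form (2.1) below. Suppose the Riemann solution $U^r$ with end states $U_\pm$ consists of a 1-rarefaction and a 3-rarefaction of arbitrary strengths, without vacuum. Let $U_0\in H^1_{\rm loc}$, $U_0-U_\pm\in H^1(\mathbb R_\pm)$ and $\inf v_0,\inf\theta_0>0$. Then the strong solution is global, $v$ and $\theta$ have uniform positive upper and lower bounds, and $\|(U-U^r)(t)\|_{L^\infty}\to0$.*

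### Previous results and what is new

On the half line, small perturbations were treated in [3–6]. Qin [4] allowed large perturbations of non-degenerate layers for $\gamma$ close to 1, and Wan, Wang and Zou [2] removed the restriction on $\gamma$. For rarefaction waves, the best large-data result we know is that of Wan, Wang and Zhao [1]. It requires the rarefaction to be weak, with a threshold depending on the data, and the layer to be weak and non-degenerate.

On the line, Matsumura and Nishihara [7] proved global stability of strong rarefactions for the isentropic system. For the full system, after the local theory of [8], Nishihara, Yang and Zhao [9] treated strong waves when either the perturbation or $\gamma-1$ is small. Huang and Wang [10] treated large perturbations for every $\gamma$; see also the refinement [11] and the recent extension [12]. These three papers also allow a contact wave, but all require weak waves.

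Theorem 1(a) removes the smallness hypothesis from [1, Theorem 1] altogether. Theorem 1(b) removes both the weakness of the rarefaction and the non-degeneracy of the layer from the stability statement [1, Theorem 2]. The layer must still be weak in terms of the data. Theorem 2 is the heat-conducting counterpart of [7].

### Method

In mass coordinates, the inviscid part of the relative entropy production has a good sign for all states. The obstruction is a heat conduction term that is not controlled where the gas is cold and dense. Section 3 estimates it with a two-point functional, in the spirit of the interaction functionals of Bony and Varadhan. A second difficulty is that the outflow boundary might overtake the fan. Section 5 excludes this up to an error $o(t)$. Section 6 then bounds the relative entropy uniformly in time.

## 2. Preliminaries

Unless stated otherwise, $c,C>0$ depend only on the gas constants and end states. We take $\delta$ small in terms of these, so that $u_-\le u_m/2$ and $u_+-u_-\ge c$.

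We use the standard local theory ([1, §3.5]; see [10] for the line). There is a unique strong solution, with $U-U_+\in C([0,T];H^1)$ and $(u_x,\theta_x)\in L^2(0,T;H^1)$. It continues as long as its $H^1$ norm stays bounded and $v,\theta$ stay bounded away from zero.

**Mass coordinates.** Put
$$
Y(t)=-u_-\int_0^t\rho(\tau,0)\,d\tau,\qquad y=Y(t)+\int_0^x\rho .
$$
Then $Y$ is nondecreasing, $x(t,y)=\int_{Y(t)}^yv$, and $x_t=u$. Spatial integrals are over $y>Y(t)$. With $h=\ln\theta$, $\Sigma=\mu u_y/v-p$ and $q=\kappa h_y/v$, the equations become
$$
v_t=u_y,\qquad u_t=\Sigma_y,\qquad c_v\theta_t=(\theta q)_y+\Sigma u_y. \tag{2.1}
$$
Consequently
$$
c_vh_t=q_y+\sigma-R\frac{u_y}v,\qquad \sigma=\frac{\mu u_y^2}{v\theta}+\frac{\kappa h_y^2}{v}. \tag{2.2}
$$
Set $D(t)=\int\sigma$. Directly from the definitions,
$$
\frac{|u_y|}v+\sqrt\theta\,|q|\le C\sqrt{\sigma p},\qquad \frac{|u_y|}\theta+\frac{|h_y|}{\sqrt\theta}\le C\sqrt{\sigma/p}. \tag{2.3}
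$$

Parametrize the rarefaction curve $\bar U(a)$ by $a=\sqrt{\gamma\bar p/\bar v}\in[a_m,a_+]$. Then
$$
\bar u'=-a\bar v'>0,\qquad \bar p'=a\bar u',\qquad c_va\bar\theta'=\bar p\,\bar u'. \tag{2.4}
$$
By (1.2), $\bar u+a\bar v\ge0$ on this curve, and $j:=-u_m/v_m\in[0,a_m]$. The fan in mass coordinates is $U^r=\bar U(a^r)$, where $a^r$ is the point of $[a_m,a_+]$ nearest to $y/t$.

**Relative entropy.** All comparison profiles $\hat U(t,y)$ below take values in one fixed compact set $\mathcal K\subset\{v,\theta>0\}$. Define
$$
\Psi=(\alpha,\psi,b)=\big(\ln(v/\hat v),\,u-\hat u,\,\ln(\theta/\hat\theta)\big),\qquad \Phi(r)=e^r-1-r,\qquad g(r)=r\ln r-r+1,
$$
$$
\eta=\eta(U|\hat U)=\tfrac12\psi^2+R\hat\theta\,\Phi(\alpha)+c_v\hat\theta\,\Phi(b),\qquad E=\int\eta,\qquad B=Y'\eta|_{y=Y}\ge0 .
$$
We have $\eta\ge c$ when $|\Psi|\ge1$. Moreover, for $U_1,U_2\in\mathcal K$,
$$
u^2+v+\theta+|\ln v|+|h|\le C(1+\eta),\qquad \eta(U|U_1)\le C\eta(U|U_2)+C|U_1-U_2|^2. \tag{2.5}
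$$
Differentiating $\eta$ and using (2.1)–(2.2) gives
$$
E'+B=\int(\mathcal V+\mathcal I)-\big[\psi(\Sigma+\hat p)+(\theta-\hat\theta)q\big]_{y=Y}, \tag{2.6}
$$
where
$$
\mathcal V=-\hat\theta\sigma+\mu\hat u_yu_y/v+\hat\theta_yq,
$$
$$
\mathcal I=-\hat u_y(p-\hat p)-(\hat u_t+\hat p_y)\psi+\hat p_t(v-\hat v)-\hat\theta_t(c_vb+R\alpha).
$$
A profile is *matched* if $(\hat u,\hat\theta)=(u_-,\theta_-)$ at $y=Y$. The last term of (2.6) then vanishes.

Fix a smooth nondecreasing $\omega$, equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$. Put $\chi_n(h)=1-\omega(h+n+1)$. This equals 1 for $h\le-n$ and 0 for $h\ge1-n$. By (2.3),
$$
\mathcal V\le-\tfrac12\hat\theta\sigma+\chi_n\hat\theta_yq+Ce^n|\hat U_y|^2p. \tag{2.7}
$$

## 3. The entropy flux through cold regions

Fix an integer $n_0\ge6$ such that $\theta_-$ and all temperatures in $\mathcal K$ exceed $e^{4-n_0}$. For integers $n\ge n_0$, let $\mathcal C(t)=\{y:h\le3-n\}$. On this set $b<-1$ and $|h|\le C\eta$.

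**Lemma 3.** *Suppose that on $[t_1,t_2]$*
$$
\sup_t\int_{\mathcal C(t)}|h|+\iint_{\mathcal C}\sigma\le N .
$$
*Then, for every smooth $\Theta$ on $[t_1,t_2]\times\mathbb R$,*
$$
\Big|\iint\chi_n\Theta_yq\Big|\le\frac Cn\,\Gamma N^2,\qquad \Gamma=\|\Theta_y\|_{L^\infty}+\int_{t_1}^{t_2}\|\Theta_{ty}(t)\|_{L^\infty}\,dt .
$$

*Proof.* The cold set is bounded and stays away from the boundary, so no boundary terms occur below. Let $M=\sup_t|\mathcal C(t)|\le2N/n$. We may assume $M>0$. For integers $k\ge n$, put
$$
m_k=Me^{-k/2},\qquad S_k=\iint_{|h+k|\le3}\sigma,\qquad A_k(r)=\iint_{|h+k|\le r}p .
$$
Note that $\sum_kS_k\le7N$.

**Step 1: the pressure at one temperature level.** We claim that
$$
A_k(2)\le C\big[(1+m_k^2)S_k+Mm_k\big]. \tag{3.1}
$$
Let $2\le r<r+d\le3$. Choose $\zeta(h)\in[0,1]$, equal to 1 for $|h+k|\le r$ and supported in $|h+k|\le r+d$, with $|\zeta'|+|\zeta''|\le Cd^{-2}$. Set
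$$
w=e^{k/2},\qquad f=\zeta(h)e^{iwu},\qquad F=\int_Y^yf .
$$
By (2.1)–(2.2), $f_t=\mathcal J_y+\mathcal S$, where
$$
\mathcal J=e^{iwu}\big(iw\zeta\Sigma+\zeta'q/c_v\big),
$$
$$
\mathcal S=e^{iwu}\Big[(w^2\zeta u_y-iw\zeta'h_y)\Sigma-(iw\zeta'u_y+\zeta''h_y)\frac q{c_v}+\frac{\zeta'}{c_v}\Big(\sigma-R\frac{u_y}v\Big)\Big].
$$
On the support of $\zeta$, $w^2\theta$ is comparable to 1. Also $|\Sigma|\le p+C\sqrt{\sigma p}$. Hence (2.3) gives $|\mathcal S|\le Cd^{-2}(\sigma+\sqrt{\sigma p})$ there.

Since $F_t=\mathcal J+\int_Y^y\mathcal S$, $\|f\|_1\le M$ and $\operatorname{Im}(\overline f\mathcal J)=w\zeta^2\Sigma$, integration by parts yields
$$
\Big|\frac d{dt}\operatorname{Im}\int\overline Ff+2w\int\zeta^2\Sigma\Big|\le2M\int|\mathcal S|,\qquad \Big|\int\overline Ff\Big|\le M^2 .
$$
Integrate in time, divide by $2w$, and use $p=\mu u_y/v-\Sigma$. This gives
$$
\begin{aligned}
A_k(r)&\le Cd^{-2}\Big[(1+m_k)\sqrt{S_kA_k(r+d)}+m_kS_k\Big]+Mm_k\\
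&\le\tfrac1{32}A_k(r+d)+Cd^{-4}\big[(1+m_k^2)S_k+Mm_k\big].
\end{aligned}
$$
Iterate along $r_l=3-2^{-l}$, $l\ge0$. Since $A_k(3)<\infty$ and $\sum_l(16/32)^l<\infty$, we obtain (3.1).

Now put $\zeta_k=\chi_k-\chi_{k+1}$, which is supported in $|h+k|\le1$. The integral to be estimated is $\sum_{k\ge n}I_k$, where $I_k=\iint\zeta_k\Theta_yq$.

**Step 2: levels with $m_k\ge1$.** By (2.3) and (3.1),
$$
|I_k|\le C\Gamma e^{k/2}\sqrt{S_kA_k(2)}\le C\Gamma M(S_k+M/m_k).
$$
The $m_k$ form a geometric sequence, so these levels contribute at most $C\Gamma MN$.

**Step 3: levels with $m_k<1$.** Put $H=-\int_h^\infty\zeta_k$ and $\chi=\chi_{k-1}(h)$. Then $|H|\le1$, and $H$ and $\zeta_k$ vanish outside $\mathcal C_k(t)=\{h\le1-k\}$. On $\mathcal C_k$ we have $\chi=1$ and $\chi'=0$. By (2.2),
$$
c_vH_t=(\zeta_kq)_y+\mathcal S_1,\qquad c_v\chi_t=(\chi'q)_y+\mathcal S_2 .
$$
Both sources are supported in $|h+k|\le2$ and bounded by $C(\sigma+\sqrt{\sigma p})$. Thus (3.1) gives
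$$
\iint(|\mathcal S_1|+|\mathcal S_2|)\le C(S_k+Mm_k).
$$
Define
$$
\xi=y-\int_Y^y\chi,\qquad \Delta=\Theta(t,y)-\Theta(t,\xi).
$$
Then $|y-\xi|\le M$ and $|\Delta|\le\Gamma M$. On $\mathcal C_k$ we have $\xi_y=0$ and $c_v\xi_t=-\int_Y^y\mathcal S_2$. Therefore, on that set,
$$
\Delta_y=\Theta_y,\qquad |\Delta_t|\le M\|\Theta_{ty}(t)\|_\infty+C\Gamma\|\mathcal S_2(t)\|_1 .
$$
Integrating by parts in $y$ and then in $t$,
$$
I_k=\iint\Delta\,\mathcal S_1-c_v\Big[\int\Delta H\Big]_{t_1}^{t_2}+c_v\iint\Delta_tH .
$$
It follows that
$$
|I_k|\le C\Gamma M\big(S_k+Mm_k+|\mathcal C_k(t_1)|+|\mathcal C_k(t_2)|\big)+CM\int\|\Theta_{ty}\|_\infty|\mathcal C_k(t)|\,dt .
$$
Since $\sum_k|\mathcal C_k(t)|\le\int_{\mathcal C(t)}|h|\le N$, these levels also contribute at most $C\Gamma MN$. The bound $M\le2N/n$ completes the proof. ∎

## 4. From entropy bounds to pointwise bounds

This section adapts methods of Kazhikhov–Shelukhin [13], Jiang [14], Li–Liang [15] and [1]. Put
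$$
\mathcal N(t)=\|(v,v^{-1},u,\theta,\theta^{-1})(t)\|_\infty+\|U_y(t)\|_2 .
$$

**Proposition 4.** *For each $N$ there is $\varepsilon_0(N)\in(0,1]$ with the following property. Suppose that on $[t_0,t_1]$ a matched profile satisfies $\|\hat U_t\|_2+\|\hat U_y\|_2\le1$ and $E\le N$, and that*
$$
\int_\tau^tD\le N'+\varepsilon_0(t-\tau)\qquad(t_0\le\tau\le t\le t_1).
$$
*Then $\mathcal N(t)$, and the integrals of $\|(u_{xx},\theta_{xx})\|_2^2$ over subintervals of length at most 1, are bounded in terms of $N,N'$ and $\mathcal N(t_0)$ only.*

*Proof.* Call a nonnegative function of time *controlled* if its integrals over subintervals of length at most 1 have such a bound. We use the uniform Gronwall lemma: if $X'\le f_1X+f_2$, with $X,f_1,f_2$ controlled and $X(t_0)$ bounded, then $X$ is bounded.

**Step 1: volume.** For the moment, constants depend only on $N$. On each unit interval $I$, (2.5) bounds the integrals of $u^2,v,\theta,|\ln v|$ and $|h|$. Estimating the oscillations of $\sqrt\theta,u,h$ on $I$ by Cauchy–Schwarz gives
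$$
\theta+u^2\le C(1+D\|v\|_\infty),\qquad |h|\le C(1+\sqrt D). \tag{4.1}
$$
Fix $t$ and a unit interval $I\subset[Y(t),\infty)$. It lies in the gas at all earlier times. For $y\in I$, put
$$
\varphi=\int_I\ln v+\frac1\mu\int_I\Big(\int_{y'}^yu\Big)dy',\qquad P=\frac1\mu\int_Ip,\qquad W=ve^{-\varphi}.
$$
Then $|\varphi|\le C$, and $P\ge c$ by Jensen's inequality. From $u_t=\Sigma_y$ and $\Sigma=\mu(\ln v)_t-p$ we get
$$
W_t+PW=\frac R\mu e^{-\varphi}\theta. \tag{4.2}
$$
Hence $\|v\|_\infty\le C(\mathcal N(t_0)+Z)$, where $Z(t)=\int_{t_0}^te^{-c(t-\tau)}D\|v\|_\infty\,d\tau$. Thus
$$
Z'\le(CD-c)Z+C\mathcal N(t_0)D .
$$
Choosing $\varepsilon_0\le c/(2C)$ bounds $Z$, and hence $v$. From now on constants may also depend on $N'$ and $\mathcal N(t_0)$.

Integrate (4.2) over $I$ and divide by $\int_IW$, which is comparable to 1. This gives $\int_\tau^tP\le C(1+t-\tau)$. By (4.1), the integral of $\inf_y\theta$ over any unit time interval is at least $c$. Thus (4.2) gives $v\ge c$ for $t\ge t_0+1$. For earlier times the same bound follows from (4.2) and the initial value.

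**Step 2: lower temperature bound.** We have $\Sigma u_y\ge-vp^2/(4\mu)\ge-C\theta^2$. The maximum principle gives
$$
\|\theta^{-1}(t)\|_\infty\le\|\theta^{-1}(\tau)\|_\infty+C(t-\tau).
$$
Every unit time interval contains a time at which $D\le C$. Hence (4.1) implies $\theta\ge c$.

**Step 3: $\|u_y\|_2^2$ and $\|\theta_y\|_2^2$ are controlled.** Test the momentum equation with $\psi$. Since $\|p-\hat p\|_2^2\le C(1+\|\theta\|_\infty)E$,
$$
\frac d{dt}\|\psi\|_2^2+c\|u_y\|_2^2\le C(1+D).
$$
So $\|u_y\|_2^2$ is controlled.

The energy $\mathcal E=c_v\theta+u^2/2$ satisfies $\mathcal E_t=(\kappa\theta_y/v+u\Sigma)_y$. Choose $k$ larger than its boundary value, and so large that $1+\mathcal E\le C\eta$ on $O=\{\mathcal E>k\}$. Test this equation with $(\mathcal E-k)_+$, and the momentum equation with $u(u^2-2k)_+$. For a sufficiently large constant $A$, the quantity
$$
X=\int(\mathcal E-k)_+^2+A\int(u^2-2k)_+^2
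$$
then satisfies
$$
X'+c\int_O(\mathcal E_y^2+u^2u_y^2)\le C\|u_y\|_2^2+C\int_Ou^2\theta^2\le C\|u_y\|_2^2+C(1+D)(1+X).
$$
Also $X\le C\|\mathcal E\|_\infty E\le C(1+D)$, so $X$ is controlled and therefore bounded. Outside $O$ we have $\theta_y^2\le C\sigma$. Hence $\|\theta_y\|_2^2$ is controlled, and so is $\|\theta\|_\infty^2\le C(1+\|\theta_y\|_2^2)$.

**Step 4: derivatives.** The function $G=\mu v_y/v-\psi$ solves
$$
G_t+\frac p\mu G=\frac{R\theta_y}v-\frac p\mu\psi+\hat u_t .
$$
Thus $(G^2)_t+cG^2\le C(\theta_y^2+\theta\psi^2+\hat u_t^2)$. Integrating in time at fixed $y$, and then in $y$, bounds $\|v_y\|_2$.

Finally, test the last two equations of (1.1) with $-u_{xx}/\rho$ and $-\theta_{xx}/\rho$. The boundary values are constant, so
$$
\frac d{dt}\|u_x\|_2^2+c\|u_{xx}\|_2^2\le C(1+D)\|u_x\|_2^2+C\big(\|\theta_x\|_2^2+\|\theta\|_\infty^2\big),
$$
$$
\frac d{dt}\|\theta_x\|_2^2+c\|\theta_{xx}\|_2^2\le C\big(\|u\|_\infty^2\|\theta_x\|_2^2+\|\theta\|_\infty^2\|u_x\|_2^2+\|u_x\|_2^3\|u_{xx}\|_2\big).
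$$
Apply the uniform Gronwall lemma to these in turn. Together with the bounds on unit intervals, this also bounds $|u|$ and $\theta$. ∎

## 5. Global existence and formation of the fan

**Proposition 5.** *Solutions with data of size $K$ are global. For $T\ge T_1(K)$,*
$$
Y(T)+\sup_{t\le T}\int\eta(U|U_+)+\int_0^TD\le CT. \tag{5.1}
$$
*Moreover, $\sup_{t\le T}\mathcal N(t)+\int_0^T(|\Sigma|+|q|)|_{y=Y}\,dt\le C(K,T)$.*

*Proof.* Use the time-independent profile
$$
(\hat u,\hat\theta)=(u_-,\theta_-)+(u_+-u_-,\theta_+-\theta_-)\,\omega(y/L),\qquad \hat p=p_+ .
$$
It is matched as long as $Y\le L$. Here $\mathcal I=\hat u_y(p_+-p)$ and $|\hat U_y|^2\le C\hat u_y/L$. For $L\ge L_0(K,n)$, we have $E(0)\le CL$, and $-\hat u_yp$ absorbs the last term of (2.7).

Let $N(t)=\sup_{[0,t]}E+\int_0^t(B+D)$. While $t\le L$ and $Y\le L$, (2.6) and Lemma 3 give
$$
N\le C_0L+\frac{C_0N^2}{nL},\qquad N(0)\le C_0L .
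$$
Fix $n>\max(n_0,4C_0^2)$. By continuity, $N<2C_0L$.

When $Y'>0$, the boundary value of $v$ is $|u_-|/Y'$. So, for large $A$, we have $B\ge cY'\ln A$ whenever $Y'\ge A$. Consequently
$$
Y(t)\le At+CL/\ln A .
$$
Fix $A\ge1$ so that the last term is at most $L/4$, and take $L=4AT$. Then $Y\le L/2$ for $t\le T$, as long as the solution exists. Proposition 4 gives continuation to time $T$ and, with the trace inequality, the last assertion. Estimate (5.1) follows from (2.5). ∎

**Proposition 6.** *Given $K$ and $\varepsilon>0$, for all sufficiently large $T$ there is $\delta_T>0$ such that, for data of size $K$ and $\delta\le\delta_T$,*
$$
Y(T)\le(a_m+\varepsilon)T,\qquad \int\eta(U|U^r)(T)\le\varepsilon T .
$$

*Proof.* By Proposition 5, we can choose $\delta_T$ so that the last term of (2.6) has $L^1(0,T)$ norm at most 1 whenever $\hat U=U_m$ at the boundary. Below, $o(T)$ is uniform over data of size $K$ and $\delta\le\delta_T$.

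Call $J\ge a_m$ *admissible* if $\sup_{t\le T}(Y(t)-Jt)\le o(T)$. By (5.1), admissible numbers exist. Their infimum is admissible; denote it by $J$.

**Step 1: comparison with a faster fan.** Fix a small $\epsilon>0$. Choose a smooth nondecreasing $\lambda(a)\ge\max(a,J)$ with $\lambda(a)=a$ for $a\ge J+\epsilon$. If $J=a_m$, simply take $\lambda(a)=a$. Solve
$$
a_t+\lambda(a)a_y=0,\qquad a(0,y)=a_m+(a_+-a_m)\,\omega\big(y/(\epsilon T)\big).
$$
The solution is a fixed smooth function of $(t/T,y/T)$, nondecreasing in $y$. It equals $a_m$ for $y\le Jt+\epsilon T$. For large $T$ this region contains the boundary throughout $[0,T]$.

Take $\hat U=\bar U(a)$, and put
$$
r=\frac{\lambda(a)}a\ge1,\qquad \pi(a)=\int_a^{a_+}(\lambda(a')-a')\,\bar u'(a')\,da'\in[0,C].
$$
Then $\pi=0$ for $y\ge Jt+3\epsilon T$. Since $Y'v+u=0$ at the boundary,
$$
\frac d{dt}\int\pi v=\int(\pi_tv-\pi_yu)=\int(\lambda-a)\,\bar u_y\,(\lambda v+u).
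$$
By (2.4), $\mathcal I-(\pi_tv-\pi_yu)=-\bar u_y\mathcal G$, where
$$
\begin{aligned}
\mathcal G&=p-\bar p+\lambda^2v-\lambda a\bar v-r\bar p\,\big(b+(\gamma-1)\alpha\big)+(\lambda-a)\bar u\\
&=r\bar p\,\big[\Phi(b-\alpha-\ln r)+\gamma\Phi(\alpha+\ln r)\big]+(\gamma-1)\bar p\,g(r)+(\lambda-a)(\bar u+a\bar v).
\end{aligned}
$$
Every term in the last line is nonnegative.

We have $p\le C\big(1+\Phi(b-\alpha-\ln r)\big)$ and $|\bar U_y|^2\le C_\epsilon\bar u_y/T$. For fixed $n$ and large $T$, the last term of (2.7) is therefore absorbed by the first term of $\mathcal G$, up to a total error $C_\epsilon e^n$. By Lemma 3 and (5.1), the cold term contributes at most $C_\epsilon T/n$. Since $n$ is arbitrary and $E(0)\le C\epsilon T+C(K)$,
$$
E(t)+c_Jt\le\int\pi v+C\epsilon T+o(T)\qquad(0\le t\le T), \tag{5.2}
$$
where
$$
c_J=(\gamma-1)\int_{a_m}^{a_+}\bar p\,\bar u'\,g\big(\max(J/a,1)\big)\,da .
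$$

**Step 2: $J=a_m$.** Suppose $J>a_m$, so that $c_J>0$. Since $\int\pi v\le C\,x(t,Jt+3\epsilon T)$, (5.2) implies, for large $T$,
$$
x(t,Jt+3\epsilon T)\ge c_1t-C\epsilon T\qquad(t\le T), \tag{5.3}
$$
with $c_1>0$ independent of $\epsilon$.

Fix $\nu\in(0,1/2)$, and take $\epsilon$ small in terms of $\nu$ and $c_1$. Suppose that $Y(t)\ge J(1-\nu/2)t$ for some $t\in[\sqrt\epsilon\,T,T]$. Consider the particles
$$
J(1-3\nu/4)t\le y\le J(1-\nu/2)t .
$$
By (5.3), at time $(1-\nu)t$ they are at distance at least $c_1t/4$ from the boundary. They all reach it by time $t$. Since $x_t=u$, Cauchy–Schwarz along these portions of their paths gives
$$
\iint u^2\ge\frac{J\nu t}4\cdot\frac{(c_1t/4)^2}{\nu t}=\frac{Jc_1^2t^2}{64}.
$$
On the other hand, (5.1), applied at time $t$, bounds the same integral by $C\nu t^2$. This is impossible for a sufficiently small fixed $\nu$.

Using (5.1) also for earlier times, we get $Y(t)\le J(1-\nu/2)t+C\sqrt\epsilon\,T$ on $[0,T]$ for large $T$. Since $\epsilon$ is arbitrarily small, $\max\{a_m,J(1-\nu/2)\}$ is admissible. This contradicts the definition of $J$.

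Thus $J=a_m$, which is the first assertion. Now $\pi=0$. At time $T$, the difference $a-a^r$ is bounded by $2\epsilon$ and supported on an interval of length $CT$. The second assertion follows from (5.2) and (2.5). ∎

## 6. A time-independent entropy bound

### 6.1. A refined inequality

For a profile $\hat U$, define its Euler residual and its viscous terms by
$$
\mathbf e[\hat U]=\big(\hat v_t-\hat u_y,\ \hat u_t+\hat p_y,\ c_v\hat\theta_t+\hat p\hat u_y\big),
$$
$$
\mathbf d[\hat U]=\big(0,\ \mu(\hat u_y/\hat v)_y,\ \kappa(\hat\theta_y/\hat v)_y+\mu\hat u_y^2/\hat v\big).
$$
Rearranging the definition of $\mathcal I$ gives $\mathcal I=-\hat u_y\Pi-\mathbf e\cdot\Xi$, where
$$
\Pi=\hat p\,[\Phi(b-\alpha)+\gamma\Phi(\alpha)]\ge0,\qquad \Xi=\big(\hat p(e^\alpha-1),\ \psi,\ b-(\gamma-1)\Phi(\alpha)\big).
$$
The sign of $\Pi$ is the convexity of the pressure used in [9]. Note that $|\Xi|\le C(\sqrt\eta+\eta)$.

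Let $\psi^*,b^*$ be the products of $\psi,b$ with a fixed smooth compactly supported function of $(\psi,b)$ that equals 1 on $[-1,1]^2$. Put $\Xi^*=(0,\psi^*,b^*)$, so that $|\Xi^*|\le C\sqrt\eta$. Finally, let $\mathcal D=\psi_y^2+b_y^2$ where $|\Psi|<1$, and $\mathcal D=\sigma$ elsewhere.

**Lemma 7.** *For a matched profile and $n\ge n_0$,*
$$
E'+B+c\int\mathcal D\le\int\Big[\chi_n\hat\theta_yq-\hat u_y\Pi+Ce^n|\hat U_y|^2(\eta+\Pi)-\mathbf e\cdot\Xi+\mathbf d\cdot\Xi^*\Big]. \tag{6.1}
$$

*Proof.* Let $\mathcal L=(\mu\hat u_y^2b^*-\mu\hat u_y\psi_y^*-\kappa\hat\theta_yb_y^*)/\hat v$. Integration by parts gives $\int\mathcal L=\int\mathbf d\cdot\Xi^*$. We have the identity
$$
\mathcal V=-\frac\kappa v(\hat\theta b_y+\hat\theta_y)b_y-\frac\mu ve^{-b}(\psi_y+\hat u_y)\big(\psi_y-(e^b-1)\hat u_y\big).
$$
Where $|\Psi|<1$, $\chi_n$ vanishes and $\mathcal L$ is the part of $\mathcal V$ linear in the perturbation. Hence $\mathcal V-\mathcal L\le-c\mathcal D+C|\hat U_y|^2\eta$ there.

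Elsewhere, $|\psi_y^*|+|b_y^*|\le C(\sqrt{\sigma v}+|\hat U_y|)$ and $1+v+p\le C(\eta+\Pi)$. So (2.7) and Young's inequality give
$$
\mathcal V-\mathcal L\le-c\sigma+\chi_n\hat\theta_yq+Ce^n|\hat U_y|^2(\eta+\Pi).
$$
Insert these bounds in (2.6). ∎

### 6.2. The profile

Let $\beta>0$ be small and $T_0$ large. For $t\ge T_0$, put $\ell=\beta\sqrt{T_0t}$ and
$$
a(t,y)=\begin{cases}a_m+(y/t-a_m)\,\omega\big((y-a_mt)/\ell\big),&y/t\le(a_m+a_+)/2,\\ a_+-(a_+-y/t)\,\omega\big((a_+t-y)/\ell\big),&\text{otherwise.}\end{cases}
$$
This function is smooth. It equals $a_m$ for $y\le a_mt+\ell$, and equals $a^r$ outside two intervals of length $2\ell$. Differentiation gives
$$
0\le a_y\le\frac Ct,\qquad |a_{yy}|+|a_{ty}|\le\frac C{t\ell},\qquad |a-a^r|\le\frac{2\ell}t,\qquad |a_t+aa_y|\le\frac{C\ell}{t^2}.
$$
Both $a_{yy}$ and $a_t+aa_y$ vanish outside those two intervals. Write $\bar U=\bar U(a)$. By (2.4), $\mathbf e[\bar U]=(a_t+aa_y)(\bar v',\bar u',c_v\bar\theta')$. Therefore
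$$
\|\mathbf e[\bar U]\|_\infty\le\frac{C\ell}{t^2},\qquad \|\mathbf e[\bar U]\|_2\le\frac{C\ell^{3/2}}{t^2},\qquad \|\mathbf d[\bar U]\|_2\le\frac C{t\sqrt\ell}. \tag{6.2}
$$

Reparametrize the layer by its own mass variable $z=\int_0^x\tilde\rho$. The bounds (1.3) persist up to a constant factor, and $\tilde U(y-jt)$ solves (2.1). We use the profile
$$
\hat U=\bar U+\tilde U(z)-U_m,\qquad z=y-Y(t).
$$
Put $N(t)=\sup_{[T_0,t]}E+\int_{T_0}^t\big(B+\int\mathcal D\big)$.

**Lemma 8.** *Let $\beta$ be sufficiently small, $n\ge n_0$, and $T_0$ sufficiently large in terms of $\beta,n$. Suppose that on $[T_0,t]$*
$$
Y(\tau)\le a_m\tau+\ell(\tau)/2,\qquad \mathcal N(\tau)\le\Lambda. \tag{6.3}
$$
*If $\delta$ is small in terms of $\Lambda$, then*
$$
N\le C_1\Big[E(T_0)+\beta^3T_0+\frac{N^2}{n\beta T_0}\Big]+C_\Lambda\delta(1+N), \tag{6.4}
$$
$$
\int_{T_0}^t\big(\|(\psi_y,b_y)\|_2^2+|Y'-j|^2\big)\le C_\Lambda(1+N). \tag{6.5}
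$$
*Here $C_1\ge1$ is independent of $\beta,n,T_0,\Lambda$, while $C_\Lambda$ may depend on $\Lambda$ and $n$.*

*Proof.* By (6.3), the profile is matched. We integrate (6.1) in time.

**Rarefaction terms.** Since $|\bar U_y|^2\le C\bar u_y/T_0$, the term $-\bar u_y\Pi$ absorbs $Ce^n|\bar U_y|^2\Pi$. Lemma 3 applies to $\Theta=\bar\theta$ with $\Gamma\le C/(\beta T_0)$, because $\mathcal D=\sigma$ on the cold set. It contributes $CN^2/(n\beta T_0)$. By (6.2), the other terms involving only $\bar U$ contribute at most
$$
C\Big[\beta^{3/2}\sqrt{T_0N}+\beta N+\sqrt{N/(\beta T_0)}+e^nN/T_0\Big].
$$
For small $\beta$ and large $T_0$, Young's inequality yields the first part of (6.4).

**Layer terms.** Where $\bar U\ne U_m$, (6.3) gives $z\ge(y-a_mt)/2\ge\ell/2$, and hence $|\bar U-U_m|\le Cz/t$. Put $\iota=\delta t^{-1}z^{-3/4}\mathbf 1_{z\ge\ell/2}$. By (1.3) and the layer equations,
$$
\mathbf e[\hat U]=\mathbf e[\bar U]+\mathbf d[\tilde U]+O\big(|Y'-j||\tilde U_z|+\iota\big),\qquad \mathbf d[\hat U]=\mathbf d[\bar U]+\mathbf d[\tilde U]+O(\iota). \tag{6.6}
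$$
Under (6.3), the quantities $\eta$, $\Pi$ and the last two components of $\Xi-\Xi^*$ are bounded by $C_\Lambda|\Psi|^2$. Also $|\chi_n\tilde\theta_zq|\le C_\Lambda|\tilde U_z||\Psi|\sqrt{\mathcal D}$. After absorbing a fraction of $\int\mathcal D$, (1.3) therefore bounds all remaining terms of (6.1) by
$$
C_\Lambda\delta\Big[\int\frac{|\Psi|^2}{(1+z)^2}+|Y'-j|^2+t^{-1}\ell^{-1/4}\sqrt E\Big]. \tag{6.7}
$$
The coefficient $t^{-1}\ell^{-1/4}$ has time integral at most $C$. If $j=0$, then $Y'=0$. If $j>0$, then
$$
B=R\theta_-\,j\,g(Y'/j). \tag{6.8}
$$
In either case $|Y'-j|^2\le C_\Lambda B$.

It remains to estimate
$$
Q_0=\iint\frac{|\Psi|^2}{(1+z)^2},\qquad Q_1=\iint(\psi_y^2+b_y^2).
$$
Since $\psi_y^2+b_y^2\le C_\Lambda(\mathcal D+|\hat U_y|^2|\Psi|^2)$, we have $Q_1\le C_\Lambda(N+\delta^2Q_0)$. This finishes the proof when there is no layer.

Otherwise $u_m<0$ and $Y'\ge c/\Lambda$. Hardy's inequality bounds the $\psi$ and $b$ parts of $Q_0$ by $4Q_1$. For $\phi=v-\hat v$, we have $\phi_t=\psi_y-\mathbf e_1$, and so
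$$
Y'\int\frac{\phi^2}{(1+z)^2}=\frac d{dt}\int\frac{\phi^2}{1+z}+Y'\phi^2|_{y=Y}-2\int\frac{\phi\,(\psi_y-\mathbf e_1)}{1+z}.
$$
The boundary term is at most $C_\Lambda B$. By (6.2) and (6.6), $\iint\mathbf e_1^2\le C_\Lambda(1+N)$. Hence $Q_0\le C_\Lambda(1+N+Q_1)$. For small $\delta$ we conclude that $Q_0+Q_1\le C_\Lambda(1+N)$. With (6.7), this proves both assertions. ∎

### 6.3. Closing the estimates

Take $n=n_0$. We choose $\beta$, $T_0$, $\Lambda$ and $\delta_0$ in this order.

Fix $\beta$ small. By Proposition 6 and (2.5), there is an arbitrarily large $T_0$, depending on $K$ and $\beta$, such that for small $\delta$
$$
E(T_0)\le C\beta^3T_0,\qquad Y(T_0)\le(a_m+\beta^3)T_0 .
$$
Here we used $\|(\hat U-U^r)(T_0)\|_2^2\le C(\beta^3T_0+\delta^2)$. Set $N_*=\beta^{5/2}T_0$. Consider the maximal interval starting at $T_0$ on which (6.3) and $N\le N_*$ hold. We improve all three bounds.

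*The boundary.* Use (6.8) and $|r-1|\le C(\sqrt{g(r)}+g(r))$. This gives
$$
|Y(t)-Y(T_0)-j(t-T_0)|\le C(\sqrt{N_*t}+N_*)\le C\beta^{1/4}\ell. \tag{6.9}
$$
The bound is trivial if $j=0$. Since $j\le a_m$ and $\beta$ is small, $Y(t)\le a_mt+\ell/4$.

*The pointwise bounds.* We have $\sigma\le C(\mathcal D+|\hat U_y|^2)$, with $C$ independent of $\Lambda$. For small $\delta$,
$$
\int_\tau^tD\le CN_*+C\ln(t/\tau)+C\delta^2(t-\tau)\le N'+\varepsilon_0(N_*)(t-\tau),
$$
where $N'$ depends only on $N_*$. Also $\|\hat U_t\|_2+\|\hat U_y\|_2\le CT_0^{-1/2}+C\Lambda\delta\le1$. Propositions 4 and 5 give $\mathcal N\le\Lambda_0(K,T_0,N_*)$, independently of $\Lambda$. We take $\Lambda=2\Lambda_0$.

*The entropy.* Finally, choose $\delta_0$ to meet the preceding restrictions and $C_\Lambda\delta_0(1+N_*)\le1$. Then (6.4) gives $N\le C\beta^3T_0+1\le N_*/2$.

By continuity, these bounds, together with (6.5) and (6.9), hold for all $t\ge T_0$. When there is no layer, every restriction on $\delta$ is satisfied automatically.

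## 7. Proofs of the theorems

### Convergence in mass coordinates

We show that $\|\Psi(t)\|_\infty\to0$. Let $t_k\to\infty$ and $y_k\ge Y(t_k)$. Translate the strips $[t_k-1,t_k]\times[y_k,\infty)$, which lie in the gas, to $[-1,0]\times[0,\infty)$.

By Proposition 4 and the equations, $U_y$ is bounded in $L^\infty_tL^2_y$ and $U_t$ in $L^2_{t,y}$ on these strips. The translates of $U$ are therefore equicontinuous. So are those of $\hat U$ and $\hat U_y$. Pass to locally uniform limits along a subsequence.

The limiting $\Psi$ is square integrable in $y$. By (6.5), it has $\psi_y=b_y=0$, so $\psi=b=0$. Now consider the momentum equation in the form
$$
\psi_t+(p-\hat p)_y=\mu\Big[\frac{\psi_y}v+\hat u_y\Big(\frac1v-\frac1{\hat v}\Big)\Big]_y+\mathbf d_2-\mathbf e_2 .
$$
By (6.2), (6.5) and (6.6), $\mathbf d_2-\mathbf e_2\to0$ in $L^2$ on the strips. In the limit,
$$
(R\hat\theta-\mu\hat u_y)(1/v-1/\hat v)
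$$
is independent of $y$ and square integrable, hence zero. The first factor is positive, since $|\hat u_y|\le C\delta$ in the limit. Thus the limiting $\Psi$ vanishes. As $(t_k,y_k)$ was arbitrary, $\|\Psi(t)\|_\infty\to0$.

### Proof of Theorem 1

Global existence and the uniform bounds are proved. Also $\bar U-U^r\to0$ in $L^2\cap L^\infty$. It remains to return to the variable $x$.

Put $x^r(t,y)=\int_{jt}^yv^r$. By (2.4), $x^r(t,at)=(\bar u+a\bar v)t$ for $a\in[a_m,a_+]$. Hence $U^r(t,y)=U^R(t,x^r(t,y))$.

Let constants now depend on $K$. We have $\|v-v^r\|_2\le C$, and $|Y-jt|\le C\sqrt t$ by (6.9). For a large fixed $A$ and $y\ge At$, both $x$ and $x^r$ lie to the right of the fan. For $Y(t)\le y\le At$, Cauchy–Schwarz gives $|x-x^r|\le C\sqrt t$. Since $|U^R_x|\le C/t$,
$$
|U^R(t,x(t,y))-U^r(t,y)|\le Ct^{-1/2}\mathbf 1_{y\le At}.
$$
This tends to zero uniformly and is bounded in $L^2$.

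For the layer, $x-\int_0^z\tilde v=\int_0^z(v-\tilde v)\to0$ uniformly for bounded $z$. For large $z$, both parametrizations of the layer are uniformly close to $U_m$. This proves uniform convergence. The $H^1$ bound follows from the bounds on $E$ and $\mathcal N$, the last display, and $\tilde U-U_m\in H^1$. ∎

### Proof of Theorem 2

Identity (2.6), Lemma 3, Proposition 4 and Lemma 7 hold on the line, with the boundary terms omitted. Shift time so that the data are prescribed at $t=T_0$. This does not affect the asymptotic statement.

For $y\ge0$, use the profile $\bar U$ of §6.2. For $y\le0$, use the corresponding profile for the 1-wave, obtained through the symmetry $(y,u)\mapsto(-y,-u)$. A wave of zero strength is represented by a constant. Both profiles equal the intermediate state near $y=0$. The resulting smooth profile satisfies $\bar u_y\ge c|\bar U_y|$ and all the bounds used for the rarefaction terms in Lemma 8.

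That part of the proof uses no pointwise bound on $U$. So, for a fixed small $\beta$ and all $T_0$ large in terms of $\beta$ and $n$,
$$
N\le C_1\Big[E(T_0)+\beta^3T_0+\frac{N^2}{n\beta T_0}\Big].
$$
By (2.5), $E(T_0)+\beta^3T_0\le C_2T_0$ once $T_0$ is large in terms of the data, with $C_2$ independent of $n$ and $T_0$. Choose first $n>\max(n_0,4C_1^2C_2/\beta)$, and then $T_0$. By continuity, $N<2C_1C_2T_0$ throughout the interval of existence.

As in §6.3, Proposition 4 now gives uniform bounds and global existence. We also have $\iint(\psi_y^2+b_y^2)<\infty$, as in Lemma 8. The compactness argument above gives $\|\Psi(t)\|_\infty\to0$. Since $\|\bar U-U^r\|_\infty\le C\ell/t\to0$, the theorem follows. ∎

## References

1. L. Wan, T. Wang, H. Zhao, *Asymptotic stability of wave patterns to compressible viscous and heat-conducting gases in the half space*, arXiv:1506.07626.
2. L. Wan, T. Wang, Q. Zou, Nonlinearity 29 (2016), 1329–1354.
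3. S. Kawashima, T. Nakamura, S. Nishibata, P. Zhu, *Stationary waves to viscous heat-conductive gases in half space: existence, stability and convergence rate*, arXiv:0912.4839.
4. X. Qin, Nonlinearity 24 (2011), 1369–1394.
5. F. Huang, J. Li, X. Shi, Commun. Math. Sci. 8 (2010), 639–654.
6. Y. Chen, H. Hong, X. Shi, arXiv:1811.08987.
7. A. Matsumura, K. Nishihara, Comm. Math. Phys. 144 (1992), 325–335.
8. S. Kawashima, A. Matsumura, K. Nishihara, Proc. Japan Acad. Ser. A 62 (1986), 249–252.
9. K. Nishihara, T. Yang, H. Zhao, SIAM J. Math. Anal. 35 (2004), 1561–1597.
10. F. Huang, T. Wang, arXiv:1502.00211.
11. Y. Peng, X. Shi, Y. Wu, arXiv:2403.15663.
12. H. Wang, R. Zhang, arXiv:2609.24700.
13. A. V. Kazhikhov, V. V. Shelukhin, J. Appl. Math. Mech. 41 (1977), 273–282.
14. S. Jiang, Comm. Math. Phys. 200 (1999), 181–193.
15. J. Li, Z. Liang, Arch. Ration. Mech. Anal. 220 (2016), 1195–1208.
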